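\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{brown}{Boundary determination theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

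\title[Multipliers and the Calder\'on problem]{Schr\"odinger operators with potentials from multiplier spaces. Uniqueness in the Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega\subset\R^n$, $n\geqslant3$, be a bounded Lipschitz domain. We prove that a complex distribution $q\in M[H^1_2(\R^n)\to H^{-1}_2(\R^n)]$ supported in $\overline\Omega$ is determined by the Cauchy data of the equation $-\Delta u+qu=0$, within the class of multipliers for which G{\aa}rding's inequality holds. We also prove that the Dirichlet-to-Neumann map determines a scalar conductivity in the class
$$
\gamma\in W^1_2(\Omega),\qquad 0<c\leqslant\gamma\leqslant C,
$$
in every dimension $n\geqslant3$. This contains Brown's conjecture on conductivities from $W^1_n(\Omega)$. A multidimensional Borg--Levinson theorem for multipliers follows. The proof uses no Carleman or restriction estimates. It shows that the obstructions to the existence of exponentially growing solutions are asymptotically fewer than the free waves available.
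\end{abstract}

\maketitle

\section{INTRODUCTION}

This paper deals with the recovery of a singular potential from boundary measurements. Throughout, $n\geqslant3$ and $\Omega\subset\R^n$ is a bounded Lipschitz domain. The form of the operator $-\Delta+q$ is bounded on $H^1_2(\R^n)$ exactly when $q$ belongs to the multiplier space
$$
M=M[H^1_2(\R^n)\to H^{-1}_2(\R^n)].
$$
Such a form is closed and sectorial on $H^1_2(\R^n)$ exactly when, for some $c,C>0$,
\begin{equation}\label{garding}
\|\nabla u\|_2^2+\re\langle q,|u|^2\rangle\geqslant c\|\nabla u\|_2^2-C\|u\|_2^2\qquad\forall\,u\in D(\R^n).
\end{equation}
We show that these two conditions, which serve to define the operator, already give uniqueness in the inverse problem.

The study of Schr\"odinger operators through multipliers between Bessel potential spaces with smoothness indices of different signs goes back to Neiman-Zade and Shkalikov \cite{NZSh}. It was continued by Bak and Shkalikov \cite{BSh} and by Belyaev and Shkalikov \cite{BelShk}. In particular, Theorem~2 of \cite{BelShk} contains the continuous embeddings
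\begin{equation}\label{emb}
H^{-1}_{n,\,unif}(\R^n)\subset M\subset H^{-1}_{2,\,unif}(\R^n).
\end{equation}
Maz'ya and Verbitsky \cite{MV} described $M$ in terms of capacities. On an interval, inverse spectral problems have been solved for all real potentials from $H^{-1}_2$; see Hryniv and Mykytyuk \cite{HM} and Savchuk and Shkalikov \cite{SavSh}. For $n\geqslant3$, the Cauchy data were known to determine the potential in the following smaller classes:

\smallskip
1) $q\in L_\infty(\Omega)$ (Sylvester and Uhlmann \cite{SU}; Nachman, Sylvester and Uhlmann \cite{NSU}; Novikov \cite{Nov});

2) $q\in L_{n/2}(\Omega)$ (Lavine and Nachman; see \cite{DKS});

3) $q$ is small in the Fefferman--Phong class with exponent $p>(n-1)/2$ (Chanillo \cite{Ch}).
\smallskip

\noindent Related results for conormal potentials and for $\delta$-interactions on hypersurfaces are due to Greenleaf, Lassas and Uhlmann \cite{GLU} and to Caro and Garc\'{\i}a \cite{CG}.

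Our first theorem covers 1)--3). The set $\cC(\gamma,q)$ of Cauchy data of the equation $-\dv(\gamma\nabla u)+qu=0$ in $\Omega$ is introduced in Definition~\ref{cauchy} below.

\begin{theorem}\label{T1}
Let $q_1,q_2\in M$ be complex distributions that are supported in $\overline\Omega$ and satisfy \eqref{garding}. If $\cC(1,q_1)=\cC(1,q_2)$, then $q_1=q_2$.
\end{theorem}

Condition \eqref{garding} holds, with no restriction on the norm, on the closure of $D(\R^n)$ in $M$. By \eqref{emb} this closure contains $H^{-1}_n(\R^n)$. The condition also holds for potentials of the Kato class, for all nonnegative measures from $M$, and for the potentials $\kappa|x-x_0|^{-2}1_\Omega$ with $\re\kappa>-(n-2)^2/4$.

Distributional potentials arise as well in Calder\'on's problem \cite{Cal}. It asks whether a scalar conductivity $\gamma$, $0<c\leqslant\gamma\leqslant C$, is determined by the Dirichlet-to-Neumann map $\Lambda_\gamma$, whose graph is $\cC(\gamma,0)$. In the plane no smoothness is needed, as Astala and P\"aiv\"arinta \cite{AP} proved. For $n\geqslant3$, after the smooth case was settled in \cite{SU}, uniqueness was obtained for the following conductivities:

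\smallskip
4) those with $3/2+\eps$ or $3/2$ derivatives in suitable spaces (Brown \cite{Br96}; P\"aiv\"arinta, Panchenko and Uhlmann \cite{PPU}; Brown and Torres \cite{BT});

5) $\gamma\in C^1(\overline\Omega)$ (Haberman and Tataru \cite{HT}) and $\gamma\in W^1_\infty(\Omega)$ (Caro and Rogers \cite{CR});

6) $\gamma\in W^1_n(\Omega)$ if $n=3,4$ (Haberman \cite{Hab}), and $\gamma\in W^s_p(\Omega)$ with certain $s>1$, $p\geqslant n$ if $n\geqslant5$ (Haberman \cite{Hab}; Ham, Kwon and Lee \cite{HKL}; Ponce-Vanegas \cite{PV}).
\smallskip

\noindent These are the strongest results in the Sobolev scale that we know of. Brown's conjecture (see \cite{BT,Hab}) asserts uniqueness in the scale-invariant class $W^1_n(\Omega)$ for all $n$. We prove it, with the exponent $n$ lowered to $2$.

\begin{theorem}\label{T2}
Let $\gamma_1,\gamma_2\in W^1_2(\Omega)$ be real functions bounded above and below by positive constants. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
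\end{theorem}

Theorem~\ref{T1} also solves an inverse spectral problem. The next statement is known for bounded potentials \cite{NSU,Nov} and for potentials from $L_{n/2}$ \cite{Poh}.

\begin{corollary}
Let $q_1,q_2\in M$ be real, compactly supported in $\Omega$, and satisfy \eqref{garding}. Suppose that the Dirichlet operators $-\Delta+q_j$ in $L_2(\Omega)$ have orthonormal bases of real eigenfunctions $\varphi_{j,m}$ with the same eigenvalues $\lambda_m$ and the same normal derivatives on $\partial\Omega$. Then $q_1=q_2$.
\end{corollary}

As in \cite{SU}, we use solutions that grow like $e^{k\cdot x}$, $k\in\R^n$. We compare the two equations through Faddeev's scattering amplitude \cite{Fad}, as in \cite{Nov}. From Haberman and Tataru \cite{HT} we take the norms weighted by the symbol of the conjugated Laplacian and the idea of averaging over $k$. Discarding operators with few large singular values is a standard device in the theory of spectral asymptotics; see Birman and Solomyak \cite{BS}.

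The new point is that we never invert the conjugated operator. Its invertibility is what requires smallness, Carleman estimates or restriction estimates in the works listed above. A Hilbert--Schmidt bound shows that, for most $k$, the equation can be solved after imposing $o(|k|^{n-2})$ linear conditions on the incident wave. The incident waves are parametrized by a sphere of dimension $n-2$ and radius $|k|$, and a nonzero potential is visible on about $|k|^{n-2}$ independent waves. So the conditions are too few to hide it.

In \S\,2 we fix the notation and collect the facts that we need. Three lemmas, on averaging, on the elimination of high frequencies and on finite rank perturbations, are proved in \S\,3. In \S\,4 they are combined into one statement about the operator $-\dv\gamma\nabla+q$, from which both theorems and the corollary are derived.

\section{BASIC DEFINITIONS AND FACTS}

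{\bf 1.} Our notation is as follows.

\smallskip
1) $H^s=H^s_2(\R^n)$, and $\|\cdot\|_p$ is the norm in $L_p$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear.

2) $D(\R^n)$ is the space of test functions. The space $C_b^\infty$ consists of the smooth functions that are bounded together with each derivative.

3) $e_\xi(x)=e^{ix\cdot\xi}$ and $\widehat f(\xi)=\langle f,e_{-\xi}\rangle$.

4) $\|\cdot\|_{\fS_1}$ and $\|\cdot\|_{\fS_2}$ are the trace norm and the Hilbert--Schmidt norm. For a compact operator $X$, the number of its singular values greater than $\eps$ is $N(\eps,X)$.

5) $\cP$ is the space of distributions of the form
\begin{equation}\label{split}
Q=Q'+Q'',\qquad Q'\in H^{-1},\quad Q''\in L_1(\R^n),
\end{equation}
where $Q'$ and $Q''$ have compact supports. Moving a bounded part of $Q''$ into $Q'$, one can make $\|Q''\|_1$ arbitrarily small. Since $n\geqslant3$ and $\widehat{Q'}$ is continuous,
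\begin{equation}\label{finite}
\int|\widehat{Q'}(\eta)|^2\,|\eta|^{-2}\,d\eta<\infty.
\end{equation}

The letters $c,C$ stand for positive constants that do not depend on the large parameters $k$, $t$, $\tau$.

\medskip
{\bf 2.} We now define the equations and their boundary data.

\begin{definition}
A distribution $q$ belongs to $M$ if
$$
|\langle q,uv\rangle|\leqslant C\|u\|_{H^1}\|v\|_{H^1}\qquad\forall\,u,v\in D(\R^n).
$$
The continuous extension of $\langle q,uv\rangle$ to $H^1\times H^1$ is denoted by $q[u,v]$.
\end{definition}

This bilinear form is symmetric. If $q$ has compact support, then the form extends to $H^1_{loc}\times H^1_{loc}$ by means of a cutoff, and
\begin{equation}\label{move}
q[\varphi u,v]=q[u,\varphi v]\qquad\forall\,\varphi\in C^\infty(\R^n).
\end{equation}

\begin{definition}
A pair $(\gamma,q)$ is \emph{admissible} if $0<c\leqslant\gamma\leqslant C$ on $\R^n$, both $\gamma-1\in H^1$ and $q\in M$ have compact support, and the form
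$$
\fa(u,v)=\int\gamma\,\nabla u\cdot\nabla v\,dx+q[u,v]
$$
satisfies
\begin{equation}\label{coercive}
\re\fa(u,\bar u)\geqslant c\|u\|_{H^1}^2-C\|u\|_2^2\qquad\forall\,u\in H^1.
\end{equation}
A \emph{global solution} for this pair is a function $u\in H^1_{loc}$ such that $\fa(u,v)=0$ for all compactly supported $v\in H^1$.
\end{definition}

Suppose that $\supp q\subset\overline\Omega$. Since $\Omega$ is Lipschitz, a function from $H^1$ that vanishes in $\Omega$ is a limit of test functions supported outside $\overline\Omega$; see \cite[Ch.~3]{McL} for this and for the trace and extension theorems. Hence $q[u,v]$ depends only on the restrictions of $u$ and $v$ to $\Omega$, and
$$
\fa^\Omega(u,v)=\int_\Omega\gamma\,\nabla u\cdot\nabla v\,dx+q[u,v]
$$
is a bounded form on $W^1_2(\Omega)$.

\begin{definition}\label{cauchy}
A function $u\in W^1_2(\Omega)$ is a \emph{solution in $\Omega$} if $\fa^\Omega(u,v)=0$ whenever $v|_{\partial\Omega}=0$. Its conormal derivative $\partial u\in H^{-1/2}(\partial\Omega)$ is defined by $\langle\partial u,v|_{\partial\Omega}\rangle=\fa^\Omega(u,v)$. The set of pairs $(u|_{\partial\Omega},\partial u)$, taken over all solutions in $\Omega$, is denoted by $\cC(\gamma,q)$.
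\end{definition}

Unique solvability of the Dirichlet problem is not assumed.

Next we write the Liouville substitution $U=\sqrt\gamma\,u$ in a form suited to admissible pairs. Put
$$
\sigma=\sqrt\gamma,\qquad\cV=\sigma H^1,\qquad\|U\|_{\cV}=\|U/\sigma\|_{H^1},\qquad\cV_{loc}=\sigma H^1_{loc}.
$$
In general $\cV\ne H^1$. The Hilbert space $\cV$ is continuously embedded in $L_2$, its compactly supported elements are dense in it, and
\begin{equation}\label{product}
\|\varphi U\|_{\cV}\leqslant\|\varphi\|_\infty\|U\|_{\cV}+C\|\nabla\varphi\|_\infty\|U\|_2,\qquad\varphi\in C_b^\infty.
\end{equation}
Since $\nabla\sigma^{-1}\in L_2$, we have $H^1\cap L_\infty\subset\cV$ and $C^\infty\subset\cV_{loc}$. In particular, an $L_2$ function with compactly supported Fourier transform belongs to $\cV\cap C_b^\infty$.

\begin{definition}
For $W\in\cV_{loc}$ let $\ell(W)=\fa(\sigma^{-1},W/\sigma)$. The restriction $Q$ of $\ell$ to smooth functions is the \emph{reduced potential} of the pair $(\gamma,q)$. For $U\in\cV_{loc}$ we denote by $QU$ the compactly supported distribution $\varphi\mapsto\ell(U\varphi)$.
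\end{definition}

The definition makes sense because $\nabla\sigma^{-1}$ and $q$ have compact supports. If $\gamma=1$, then $Q=q$. If $q=0$, then
\begin{equation}\label{Qcond}
\langle Q,\varphi\rangle=\int\bigl(|b|^2\varphi-b\cdot\nabla\varphi\bigr)\,dx,\qquad b=\nabla\log\sigma.
\end{equation}

For $k\in\R^n$ consider the operator $P_k=-e^{-k\cdot x}\Delta e^{k\cdot x}$, with symbol
$$
p_k(\xi)=|\xi|^2-|k|^2-2ik\cdot\xi,
$$
and the form
$$
a_k(U,V)=\int\gamma\,(\nabla u+ku)\cdot(\nabla v-kv)\,dx+q[u,v],\qquad u=U/\sigma,\quad v=V/\sigma.
$$
This form is bounded on $\cV\times\cV$. It is also defined when $U,V\in\cV_{loc}$ and one of them has compact support. In that case \eqref{move} gives $a_k(U,V)=\fa(e^{k\cdot x}u,e^{-k\cdot x}v)$.

\begin{lemma}\label{liouville}
Let $(\gamma,q)$ be admissible. Then $Q\in\cP$, and for every $\eps>0$
\begin{equation}\label{ell}
|\ell(W)|\leqslant\eps\|W\|_{\cV}+C_\eps\|W\|_2\qquad\forall\,W\in\cV.
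\end{equation}
If $U\in\cV_{loc}$, $\varphi\in C^\infty$, and one of them has compact support, then
\begin{align}
a_k(U,\varphi)&=\int U\,P_{-k}\varphi\,dx+\ell(U\varphi),\label{id1}\\
a_k(\varphi,U)&=\int U\,P_k\varphi\,dx+\ell(U\varphi).\label{id2}
\end{align}
Formula \eqref{id1} also holds if $U\in\cV$, $\varphi\in L_2$ and $\widehat\varphi$ has compact support.
\end{lemma}

\begin{proof}
The functional $F=\fa(\sigma^{-1},\cdot)$ is a compactly supported element of $H^{-1}$, and $\ell(W)=\langle F,W/\sigma\rangle$. Approximating $F$ by $L_2$ functions, we get \eqref{ell}. Write $F=f_0+\dv f$ with compactly supported $f_0,f\in L_2$. Then
$$
Q=\dv(\sigma^{-1}f)+\bigl(\sigma^{-1}f_0-f\cdot\nabla\sigma^{-1}\bigr)\in\cP.
$$

The function $U=\sigma u$ belongs to $W^1_{1,loc}$, and almost everywhere
$$
\gamma\nabla u\cdot\nabla(\varphi/\sigma)-\gamma\nabla\sigma^{-1}\cdot\nabla(u\varphi)=(\sigma\nabla u+u\nabla\sigma)\cdot\nabla\varphi=\nabla U\cdot\nabla\varphi.
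$$
Also $q[u,\varphi/\sigma]=q[\sigma^{-1},u\varphi]$ by \eqref{move}. This proves \eqref{id1} for $k=0$. Applying that case to $e^{k\cdot x}U$ and $e^{-k\cdot x}\varphi$, we get \eqref{id1} for all $k$. Formula \eqref{id2} follows because $a_k(\varphi,U)=a_{-k}(U,\varphi)$. Finally, if $\varphi\in L_2$ and $\widehat\varphi$ has compact support, then both sides of \eqref{id1} are continuous in $U\in\cV$.
\end{proof}

\medskip
{\bf 3.} We shall use the following properties of singular values \cite[Ch.~11]{BS}. The number $N(\eps,X)$ is the least rank of an operator $F$ with $\|X-F\|\leqslant\eps$. One can take $F=X\Pi$, where $\Pi$ is an orthogonal projection of rank $N(\eps,X)$. Moreover,
\begin{equation}\label{kyfan}
N(2\eps,X+Y)\leqslant N(\eps,X)+N(\eps,Y),\qquad N(\eps,X)\leqslant\eps^{-p}\|X\|_{\fS_p}^p\quad(p=1,2).
\end{equation}

The only result on inverse problems that we use without proof is due to Brown \cite{Br01}. It is needed for Theorem~\ref{T2} alone, and it plays the same role in \cite{Hab}.

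\begin{brown}
Let $\gamma_1,\gamma_2\in W^1_1(\Omega)$ be bounded above and below by positive constants. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then the traces of $\gamma_1$ and $\gamma_2$ agree almost everywhere on $\partial\Omega$.
\end{brown}

\section{THREE LEMMAS}

Fix a number $R\geqslant2$; it will be chosen in Lemma~\ref{elimination}. For $k\in\R^n$ with $t=|k|\geqslant1$ put
$$
\Sigma_k=\{\xi:p_k(\xi)=0\}=\{\xi:|\xi|=t,\ \xi\cdot k=0\},\qquad\cB_k=\{\xi:|\xi|\leqslant Rt\}.
$$
Let $\nu_k^0$ be the $(n-2)$-dimensional surface measure on $\Sigma_k$, and let
$$
d\nu_k^1=(2\pi)^{-n}\,1_{\cB_k}\,|p_k|^{-1}\,d\xi,\qquad\nu_k=\nu_k^0+\nu_k^1.
$$
The measures $\nu_k^0$ and $\nu_k^1$ are even and mutually singular. Thus
$$
Z:=L_2(\nu_k)=Z_0\oplus Z_1,\qquad Z_i=L_2(\nu_k^i),
$$
and we write $g=(g_0,g_1)$ for $g\in Z$.

Fix a unit vector $k_0$ and omit the index $k$ when $k=k_0$. If $k=tOk_0$ with $O$ orthogonal, then $\nu_k^i$ is $t^{n-2}$ times the image of $\nu^i$ under the map $tO$. We have $|p(\xi)|\geqslant c\dist(\xi,\Sigma)$. For $s\leqslant r\leqslant1$, the points of a ball of radius $r$ that lie within distance $s$ of $\Sigma$ fill a volume at most $Cs^2r^{n-2}$. It follows that $\nu^1$ is finite and that, for all balls $B(\xi,r)$,
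\begin{equation}\label{balls}
\begin{gathered}
\nu_k^0(B(\xi,r))\leqslant Cr^{n-2},\qquad\nu^1(B(\xi,r))\leqslant Cr^{n-2}\min(r,1),\\
\nu_k(\R^n)=Ct^{n-2}.
\end{gathered}
\end{equation}

For a distribution $Q$ with continuous Fourier transform, define a Hilbert--Schmidt operator in $Z$ by
$$
(T_k(Q)g)(\xi)=\int\widehat Q(\xi-\xi')\,g(\xi')\,d\nu_k(\xi').
$$
Its blocks are denoted by $T_k^{ij}(Q)\colon Z_j\to Z_i$. The singular values of these blocks depend continuously on $k$, as one sees by transferring the kernels to the fixed space $L_2(\nu)$.

Let $\E_\tau$, $\tau\geqslant1$, be the mean over $k=tOk_0$, where $O$ is distributed according to the Haar probability measure and $t\in[\tau,2\tau]$ according to $dt/(t\log2)$. For a nonnegative function that is not known to be measurable, $\E_\tau$ means the upper integral.

\begin{definition}
A family of compact operators $X_k$ is \emph{negligible} if
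$$
\lim_{\tau\to\infty}\tau^{2-n}\,\E_\tau N(\eps,X_k)=0\qquad\forall\,\eps>0.
$$
\end{definition}

By \eqref{kyfan}, a finite sum of negligible families is negligible.

\begin{lemma}\label{averaging}
Let $Q\in\cP$.

a) If $(i,j)\ne(0,0)$, then the family $T_k^{ij}(Q)$ is negligible.

b) If the family $T_k^{00}(Q)$ is negligible, then $Q=0$.
\end{lemma}

\begin{proof}
Let $\Phi\geqslant0$ be a Borel function. For $v\ne0$, polar coordinates give
$$
\E_\tau\Phi(tOv)=c_n\int_{\tau|v|\leqslant|\eta|\leqslant2\tau|v|}\Phi(\eta)\,|\eta|^{-n}\,d\eta.
$$
Since $n\geqslant3$, the measures $\nu^i$ have no atoms. By scaling and Fubini's theorem,
\begin{equation}\label{mean}
\E_\tau\iint\Phi(\xi-\xi')\,d\nu_k^i(\xi)\,d\nu_k^j(\xi')\asymp\tau^{2n-4}\int\Phi(\eta)\,m_{ij}\Bigl(\frac{|\eta|}{\tau}\Bigr)\frac{d\eta}{|\eta|^n},
\end{equation}
where $\asymp$ denotes a two-sided estimate and
$$
m_{ij}(r)=(\nu^i\times\nu^j)\{(\xi,\xi'):r/2\leqslant|\xi-\xi'|\leqslant r\}.
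$$
By \eqref{balls} we have $m_{00}(r)\leqslant Cr^{n-2}$, and $m_{ij}(r)\leqslant Cr^{n-2}\min(r,1)$ if $(i,j)\ne(0,0)$. Also $m_{00}(r)\geqslant cr^{n-2}$ for $r\leqslant1$.

Take a decomposition \eqref{split} and apply \eqref{mean} to $\Phi=|\widehat{Q'}|^2$. We obtain
\begin{equation}\label{HS0}
\tau^{2-n}\,\E_\tau\|T_k^{00}(Q')\|_{\fS_2}^2\leqslant C\int\frac{|\widehat{Q'}(\eta)|^2}{|\eta|^2}\,d\eta<\infty
\end{equation}
and, for $(i,j)\ne(0,0)$,
\begin{equation}\label{HS1}
\tau^{2-n}\,\E_\tau\|T_k^{ij}(Q')\|_{\fS_2}^2\leqslant C\int\frac{|\widehat{Q'}(\eta)|^2}{|\eta|^2}\min\Bigl(\frac{|\eta|}{\tau},1\Bigr)d\eta\longrightarrow0.
\end{equation}
The limit follows from \eqref{finite} by dominated convergence.

If $f\in L_1(\R^n)$, then $T_k(f)$ is the integral, against $f(x)\,dx$, of the rank one operators with kernels $e^{-ix\cdot\xi}e^{ix\cdot\xi'}$. Each of them has trace norm $\nu_k(\R^n)$. Therefore
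\begin{equation}\label{trace}
\|T_k^{ij}(f)\|_{\fS_1}\leqslant Ct^{n-2}\|f\|_1\qquad\text{for all }i,j.
\end{equation}

a) By \eqref{kyfan}, \eqref{HS1} and \eqref{trace},
$$
\limsup_{\tau\to\infty}\tau^{2-n}\,\E_\tau N(2\eps,T_k^{ij}(Q))\leqslant C\eps^{-1}\|Q''\|_1.
$$
The right-hand side can be made arbitrarily small.

b) Choose $\omega\in D(\R^n)$ with $\omega\geqslant0$ and $\omega=1$ on the unit ball. Define a Schwartz function $\psi$ by $\widehat\psi=\omega\widehat Q$, and put $T=T_k^{00}(Q)$, $B=T_k^{00}(\psi)$. The Schur test and \eqref{balls} give $\|B\|\leqslant C$, and \eqref{trace} gives $\|B\|_{\fS_1}\leqslant Ct^{n-2}$. Furthermore,
$$
\tr(B^*T)=\iint(\omega|\widehat Q|^2)(\xi-\xi')\,d\nu_k^0(\xi)\,d\nu_k^0(\xi').
$$
So \eqref{mean} and the lower bound for $m_{00}$ imply
\begin{equation}\label{lower}
\tau^{2-n}\,\E_\tau\tr(B^*T)\geqslant c\int_{|\eta|\leqslant1}|\widehat Q(\eta)|^2|\eta|^{-2}\,d\eta.
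\end{equation}

Given $\eps>0$, take a decomposition \eqref{split} with $\|Q''\|_1\leqslant\eps$. Let $\Pi$ be an orthogonal projection of rank $N(\eps,T)$ such that $\|T(I-\Pi)\|\leqslant\eps$. Writing
$$
T=T(I-\Pi)+T_k^{00}(Q'')\Pi+T_k^{00}(Q')\Pi,
$$
we find
$$
\tr(B^*T)\leqslant\eps\|B\|_{\fS_1}+\|B\|\,\|T_k^{00}(Q'')\|_{\fS_1}+\|B\|\,N(\eps,T)^{1/2}\,\|T_k^{00}(Q')\|_{\fS_2}.
$$
The first two terms are at most $C\eps t^{n-2}$, with $C$ independent of $\eps$. The mean of the third is $o(\tau^{n-2})$, by the Cauchy--Schwarz inequality, \eqref{HS0} and the hypothesis. Letting first $\tau\to\infty$ and then $\eps\to0$ in \eqref{lower}, we see that $\widehat Q$ vanishes on the unit ball. Since $\widehat Q$ is entire, $Q=0$.
\end{proof}

The second lemma reduces the differential equation to an equation in $Z$. The potential need not be a small perturbation at high frequencies, and \eqref{coercive} is used there instead. For an admissible pair define
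$$
\cL_k=\{\varphi\in L_2:\supp\widehat\varphi\subset\cB_k\},\qquad\cW_k=\{w\in\cV:\widehat w=0\text{ a.e. on }\cB_k\}.
$$
The subspace $\cW_k$ is closed in $\cV$ and invariant under complex conjugation. Since $\cL_k\subset\cV$, we have the direct sum decomposition
\begin{equation}\label{direct}
\cV=\cL_k\dotplus\cW_k.
\end{equation}
For $g\in Z$ put
$$
(\cE g)(x)=\int e^{ix\cdot\xi}g(\xi)\,d\nu_k(\xi).
$$
Then $\cE g\in C_b^\infty$. Let $J$ be the unitary operator of multiplication by $p_k/|p_k|$ in $Z_1$. The symbol $p_k$ vanishes on $\Sigma_k$ and is bounded on $\cB_k$, so
\begin{equation}\label{PE}
P_k\cE g\in\cL_k,\qquad\widehat{P_k\cE g}=Jg_1\ \text{ a.e. on }\cB_k.
\end{equation}
Note also that
\begin{equation}\label{lowrep}
|p_k|\widehat\varphi\in Z_1\quad\text{and}\quad\varphi=\cE(0,|p_k|\widehat\varphi)\qquad\forall\,\varphi\in\cL_k.
\end{equation}

\begin{lemma}\label{elimination}
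Let $(\gamma,q)$ be admissible, with reduced potential $Q$, and let $R$ be sufficiently large. Then for $t=|k|\geqslant1$ there are bounded operators $K_k\colon Z\to\cW_k$ and $A_k\colon Z\to Z$ with the following properties.

a) $\|A_k-T_k(Q)\|_{\fS_1}=o(t^{n-2})$ as $t\to\infty$, uniformly in the direction of $k$.

b) Let $U=\cE g+w$, where $g\in Z$ and $w\in\cW_k$. The function $e^{k\cdot x}U/\sigma$ is a global solution if and only if
\begin{equation}\label{reduced}
w=K_kg,\qquad Jg_1+(A_kg)_1=0.
\end{equation}

c) If \eqref{reduced} holds, then $P_kU$ has compact support and
$$
(A_kg)_0=-\widehat{P_kU}\big|_{\Sigma_k}.
$$
\end{lemma}

\begin{proof}
Let $w=\sigma u\in\cW_k$. By Plancherel's theorem,
$$
\int\sigma^{-1}|w|^2\,dx=\int w\bar u\,dx\leqslant(Rt)^{-1}\|w\|_2\|\nabla u\|_2.
$$
Hence
\begin{equation}\label{poincare}
\|w\|_2\leqslant\|\sigma\|_\infty(Rt)^{-1}\|w\|_{\cV}.
\end{equation}
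The terms of $a_k(w,\bar w)$ that are linear in $k$ have a purely imaginary sum. So \eqref{coercive} and \eqref{poincare} give
\begin{equation}\label{high}
\re a_k(w,\bar w)=\re\fa(u,\bar u)-t^2\|w\|_2^2\geqslant c\|w\|_{\cV}^2
\end{equation}
for all $t\geqslant1$, provided that $R$ is large enough. This is the only condition on $R$.

Let $\delta(t)$ be the supremum of $|\ell(e_\xi w)|$ over all $\xi\in\cB_k$ and all $w\in\cW_k$ with $\|w\|_{\cV}\leqslant1$. It depends on $k$ only through $t$. For such $\xi$ and $w$, estimates \eqref{product} and \eqref{poincare} yield
$$
\|e_\xi w\|_{\cV}\leqslant C,\qquad\|e_\xi w\|_2\leqslant C/t.
$$
By \eqref{ell}, $\delta(t)\to0$ as $t\to\infty$.

Define $G_k\colon\cW_k\to Z$ by $(G_kw)(\xi)=\widehat{Qw}(\xi)=\ell(e_{-\xi}w)$. If $\{w_m\}$ is an orthonormal basis of $\cW_k$, then
$$
\|G_k\|_{\fS_2}^2=\int\sum_m|\ell(e_{-\xi}w_m)|^2\,d\nu_k(\xi)\leqslant C\delta(t)^2t^{n-2}.
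$$
By \eqref{high} and the Lax--Milgram theorem, for each $g\in Z$ there is a unique $K_kg\in\cW_k$ such that
\begin{equation}\label{defK}
a_k(K_kg,V)=-\ell(V\cE g)=-\int g(\xi)\,(G_kV)(-\xi)\,d\nu_k(\xi)\qquad\forall\,V\in\cW_k.
\end{equation}
Thus $K_k$ is the composition of a reflection in $Z$, the transpose of $G_k$, and an operator of norm at most $1/c$. Therefore $\|K_k\|_{\fS_2}\leqslant C\|G_k\|_{\fS_2}$. We set
$$
A_k=T_k(Q)+G_kK_k.
$$
Then $\|A_k-T_k(Q)\|_{\fS_1}\leqslant C\delta(t)^2t^{n-2}$, which proves a).

Now let $U=\cE g+w$. For compactly supported $V\in\cV$, formula \eqref{id2} gives
\begin{equation}\label{weak}
a_k(U,V)=\int V\,P_k\cE g\,dx+\ell(V\cE g)+a_k(w,V).
\end{equation}
By \eqref{PE} and \eqref{product}, the right-hand side is continuous in $V\in\cV$. So $e^{k\cdot x}U/\sigma$ is a global solution if and only if this right-hand side vanishes on both summands of \eqref{direct}.

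For $V\in\cW_k$ the integral in \eqref{weak} is zero. By \eqref{defK}, vanishing on $\cW_k$ therefore means that $w=K_kg$. In this case
\begin{equation}\label{AQ}
\widehat{QU}=T_k(Q)g+G_kw=A_kg\qquad\text{in }Z.
\end{equation}

An element of $\cL_k$ has the form $V=\int_{\cB_k}\psi(\xi)e_{-\xi}\,d\xi$ with an arbitrary $\psi\in L_2(\cB_k)$. Here $\int wP_{-k}V\,dx=0$, so $a_k(w,V)=\ell(wV)$ by the last assertion of Lemma~\ref{liouville}. By \eqref{PE}, the right-hand side of \eqref{weak} equals
$$
\int V\,P_k\cE g\,dx+\ell(UV)=\int_{\cB_k}\psi\,\bigl(Jg_1+\widehat{QU}\bigr)\,d\xi.
$$
Together with \eqref{AQ}, this proves b).

Finally, if \eqref{reduced} holds, then $a_k(U,\varphi)=0$ for all $\varphi\in D(\R^n)$. By \eqref{id1} this means that $P_kU=-QU$, and c) follows from \eqref{AQ}.
\end{proof}

The second equation in \eqref{reduced} may have no solution $g_1$ for a given $g_0$, or many. For this reason we work with a linear relation in place of a scattering operator. For a bounded operator $A$ in $Z$ put
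$$
\cS(A)=\{(g_0,(Ag)_0):g\in Z,\ Jg_1+(Ag)_1=0\}\subset Z_0\times Z_0.
$$

\begin{lemma}\label{rank}
For $j=1,2$ let $A^{(j)}=(T^{(j)}\oplus0)+X^{(j)}$, where $T^{(j)}$ is compact in $Z_0$ and $X^{(j)}$ is compact in $Z$. If $\cS(A^{(1)})\subset\cS(A^{(2)})$, then
$$
N(4\eps,T^{(1)}-T^{(2)})\leqslant N(\eps,X^{(1)})+N(\eps,X^{(2)}),\qquad0<\eps\leqslant1/2.
$$
\end{lemma}

\begin{proof}
We first consider one operator and omit the index $j$. Write $X=Y+F$, where $\|Y\|\leqslant\eps$ and $F$ has rank $r=N(\eps,X)$. The operator $J+Y^{11}$ has an inverse of norm at most $2$. For $h\in Z_0$ define
$$
\Gamma h=\bigl(h,\,-(J+Y^{11})^{-1}Y^{10}h\bigr),\qquad Sh=Th+(Y\Gamma h)_0.
$$
Then $\|\Gamma\|\leqslant2$ and $\|S-T\|\leqslant2\eps$. If $Fg=0$, then the equation $Jg_1+(Ag)_1=0$ is equivalent to $g=\Gamma g_0$, and it implies $(Ag)_0=Sg_0$. This has two consequences.

\smallskip
(i) We have $(h,Sh)\in\cS(A)$ for all $h$ in $\ker F\Gamma$, a subspace of codimension at most $r$ in $Z_0$.

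(ii) The pairs in $\cS(A)$ that come from solutions $g$ with $Fg=0$ lie on the graph of $S$. They form a subspace of codimension at most $r$ in $\cS(A)$.
\smallskip

By (i) and the hypothesis, the linear map $h\mapsto(h,S^{(1)}h)$ sends a subspace of $Z_0$ of codimension at most $r^{(1)}$ into $\cS(A^{(2)})$. By (ii), after at most $r^{(2)}$ further linear conditions on $h$, its values lie on the graph of $S^{(2)}$. So $S^{(1)}-S^{(2)}$ has rank at most $r^{(1)}+r^{(2)}$. Its distance from $T^{(1)}-T^{(2)}$ is at most $4\eps$.
\end{proof}

\section{PROOFS OF THE MAIN THEOREMS}

Both theorems rest on the following statement.

\begin{proposition}
Let $(\gamma_1,q_1)$ and $(\gamma_2,q_2)$ be admissible pairs. Suppose that $\gamma_1=\gamma_2$ outside $\Omega$, that $q_1$ and $q_2$ are supported in $\overline\Omega$, and that $\cC(\gamma_1,q_1)=\cC(\gamma_2,q_2)$. Then the reduced potentials $Q_1$ and $Q_2$ coincide.
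\end{proposition}

\begin{proof}
Objects attached to the two pairs carry the index $j=1,2$. We take one number $R$ for which Lemma~\ref{elimination} holds for both pairs. Then $Z$, $\cE$ and $J$ do not depend on $j$.

{\it Step 1.} We show that for every global solution $u_1$ for the first pair there is a global solution $u_2$ for the second pair with $u_2=u_1$ outside $\Omega$.

The restriction of $u_1$ is a solution in $\Omega$. Let $\widetilde u$ be a solution in $\Omega$ for the second pair with the same Cauchy data. Put $u_2=\widetilde u$ in $\Omega$ and $u_2=u_1$ elsewhere. The traces agree, so $u_2\in H^1_{loc}$. For every compactly supported $v\in H^1$,
$$
\fa_2(u_2,v)=\langle\partial\widetilde u,v|_{\partial\Omega}\rangle+\int_{\R^n\setminus\Omega}\gamma_1\nabla u_1\cdot\nabla v\,dx=\fa_1(u_1,v)=0.
$$

{\it Step 2.} We show that
\begin{equation}\label{inclusion}
\cS(A_k^{(1)})\subset\cS(A_k^{(2)}),\qquad|k|\geqslant1.
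\end{equation}
Let $Jg_1+(A_k^{(1)}g)_1=0$. Put $w=K_k^{(1)}g$ and $U=\cE g+w$. By Lemma~\ref{elimination}\,b), the function $u_1=e^{k\cdot x}U/\sigma_1$ is a global solution for the first pair. Take $u_2$ from Step~1 and put
$$
\widetilde U=e^{-k\cdot x}\sigma_2u_2\in\cV^{(2)}_{loc}.
$$
The difference $\widetilde U-U$ is an $L_2$ function supported in $\overline\Omega$.

The function $\widetilde U-\cE g$ belongs to $\cV^{(2)}_{loc}$. Outside a large ball it equals $w$, and there $\sigma_1=\sigma_2=1$. Hence it belongs to $\cV^{(2)}$. By \eqref{direct} and \eqref{lowrep} we can write
$$
\widetilde U=\cE\widetilde g+\widetilde w,\qquad\widetilde g\in Z,\quad\widetilde g_0=g_0,\quad\widetilde w\in\cW_k^{(2)}.
$$
Lemma~\ref{elimination}\,b), applied to the second pair, gives $J\widetilde g_1+(A_k^{(2)}\widetilde g)_1=0$.

The Fourier transform of $P_k(\widetilde U-U)$ is $p_k$ times an entire function, so it vanishes on $\Sigma_k$. By Lemma~\ref{elimination}\,c) we get $(A_k^{(2)}\widetilde g)_0=(A_k^{(1)}g)_0$. This proves \eqref{inclusion}.

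{\it Step 3.} Write
$$
A_k^{(j)}=\bigl(T_k^{00}(Q_j)\oplus0\bigr)+X_k^{(j)}.
$$
The operator $X_k^{(j)}$ is the sum of $A_k^{(j)}-T_k(Q_j)$ and the three other blocks of $T_k(Q_j)$. The first summand is negligible by Lemma~\ref{elimination}\,a) and \eqref{kyfan}. The blocks are negligible by Lemma~\ref{averaging}\,a), since $Q_j\in\cP$. So both families $X_k^{(j)}$ are negligible.

By \eqref{inclusion} and Lemma~\ref{rank}, the family $T_k^{00}(Q_1-Q_2)$ is negligible as well. Lemma~\ref{averaging}\,b) now gives $Q_1=Q_2$.
\end{proof}

\medskip
{\bf Proof of Theorem \ref{T1}.}
The pairs $(1,q_j)$ are admissible by \eqref{garding}, and their reduced potentials are $q_j$. The Proposition applies. \qed

\medskip
{\bf Proof of Theorem \ref{T2}.}

{\it Step 1.} Extend $\log\gamma_1$ to a real, bounded, compactly supported function from $H^1$. To do so, take any real $H^1$ extension, truncate its values, and multiply by a cutoff. This defines $\gamma_1$ on $\R^n$. Put $\gamma_2=\gamma_1$ outside $\Omega$.

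By the boundary determination theorem the traces of the two conductivities agree, so $\gamma_2-1\in H^1$. The pairs $(\gamma_j,0)$ are therefore admissible, and the Proposition gives $Q_1=Q_2$.

{\it Step 2.} The passage from $Q$ to $\gamma$ is the usual one; cf.\ \cite{Br96,Hab}. Put $b_j=\nabla\log\sigma_j$ and $\theta=\log(\sigma_1/\sigma_2)$. Then $\theta\in H^1\cap L_\infty$ has compact support and $\nabla\theta=b_1-b_2$. By \eqref{Qcond},
$$
\int\nabla\theta\cdot\bigl(\nabla\varphi-(b_1+b_2)\varphi\bigr)\,dx=0\qquad\forall\,\varphi\in D(\R^n).
$$
Mollification and dominated convergence extend this identity to all compactly supported $\varphi\in H^1\cap L_\infty$. For $\varphi=\sigma_1\sigma_2\theta$ it becomes
$$
\int\sigma_1\sigma_2|\nabla\theta|^2\,dx=0.
$$
Hence $\theta=0$, that is, $\gamma_1=\gamma_2$. \qed

\medskip
{\bf Proof of the Corollary.}
We follow the scheme of \cite{NSU}. The normal derivative $\partial\varphi_{j,m}$ is understood as in Definition~\ref{cauchy}, for the potential $q_j-\lambda_m1_\Omega$.

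Fix a real $f\in H^{1/2}(\partial\Omega)$. For large $s>0$, condition \eqref{garding} gives a unique solution $u_j=u_j(s)$ in $\Omega$ for the pair $(1,q_j+s1_\Omega)$ with trace $f$. It is real and depends smoothly on $s$. Put
$$
E_j(s)=\langle\partial u_j,f\rangle=\fa_j^\Omega(u_j,u_j)+s\|u_j\|_{L_2(\Omega)}^2,
$$
where $\fa_j^\Omega$ is the form of the pair $(1,q_j)$. Pairing the equation for $u_j$ with $\varphi_{j,m}$, and the equation for $\varphi_{j,m}$ with $u_j$, we obtain
$$
(\lambda_m+s)\int_\Omega u_j\varphi_{j,m}\,dx=-\langle\partial\varphi_{j,m},f\rangle.
$$
Since $du_j/ds$ has zero trace, it follows that
$$
E_j'(s)=\|u_j(s)\|_{L_2(\Omega)}^2=\sum_m\frac{\langle\partial\varphi_{j,m},f\rangle^2}{(\lambda_m+s)^2}.
$$
So $E_1-E_2$ is constant in $s$, and $\|u_j(s)\|_{L_2(\Omega)}\to0$ as $s\to\infty$.

Let $\chi$ be a real test function supported in $\Omega$ and equal to $1$ near the supports of $q_1$ and $q_2$. Testing the equation with $\chi^2u_j$, we get
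$$
\fa_j^\Omega(\chi u_j,\chi u_j)+s\|\chi u_j\|_2^2=\int|\nabla\chi|^2u_j^2\,dx\longrightarrow0.
$$
By \eqref{garding}, $\chi u_j\to0$ in $H^1$. Since $u_1$ and $u_2$ have the same trace,
$$
E_1(s)-E_2(s)=(q_1-q_2)[\chi u_1,\chi u_2]\longrightarrow0.
$$
Thus $E_1(s)=E_2(s)$ for all large $s$ and all real $f$. By polarization, the potentials $q_1+s1_\Omega$ and $q_2+s1_\Omega$ have the same Cauchy data. Theorem~\ref{T1} gives $q_1=q_2$. \qed

\begin{remark}
The exponent $2$ in Theorem~\ref{T2} is where this argument stops, because for $\nabla\gamma\notin L_2$ formula \eqref{Qcond} no longer defines a distribution. We make no assertion about uniqueness below $W^1_2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AP} Astala K., P\"aiv\"arinta L., \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math., {\bf 163} (2006), 265--299.

\bibitem{BSh} Bak J.-G., Shkalikov A.~A., \emph{Multipliers in dual Sobolev spaces and Schr\"odinger operators with distribution potentials}, Math. Notes, {\bf 71} (2002), 587--594.

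\bibitem{BelShk} Belyaev A.~A., Shkalikov A.~A., \emph{Multipliers in Bessel potential spaces with smoothness indices of different sign}, St. Petersburg Math. J., {\bf 30} (2019), 203--218; arXiv:1801.01830.

\bibitem{BS} Birman M.~S., Solomyak M.~Z., \emph{Spectral theory of self-adjoint operators in Hilbert space}, Reidel, Dordrecht, 1987.

\bibitem{Br96} Brown R.~M., \emph{Global uniqueness in the impedance-imaging problem for less regular conductivities}, SIAM J. Math. Anal., {\bf 27} (1996), 1049--1056.

\bibitem{Br01} Brown R.~M., \emph{Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result}, J. Inverse Ill-Posed Probl., {\bf 9} (2001), 567--574.

\bibitem{BT} Brown R.~M., Torres R.~H., \emph{Uniqueness in the inverse conductivity problem for conductivities with $3/2$ derivatives in $L^p$, $p>2n$}, J. Fourier Anal. Appl., {\bf 9} (2003), 563--574.

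\bibitem{Cal} Calder\'on A.~P., \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{CG} Caro P., Garc\'{\i}a A., \emph{Scattering with critically-singular and $\delta$-shell potentials}, Comm. Math. Phys., {\bf 379} (2020), 543--587.

\bibitem{CR} Caro P., Rogers K.~M., \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi, {\bf 4} (2016), e2.

\bibitem{Ch} Chanillo S., \emph{A problem in electrical prospection and an $n$-dimensional Borg--Levinson theorem}, Proc. Amer. Math. Soc., {\bf 108} (1990), 761--767.

\bibitem{DKS} Dos Santos Ferreira D., Kenig C.~E., Salo M., \emph{Determining an unbounded potential from Cauchy data in admissible geometries}, Comm. Partial Differential Equations, {\bf 38} (2013), 50--68.

\bibitem{Fad} Faddeev L.~D., \emph{Increasing solutions of the Schr\"odinger equation}, Dokl. Akad. Nauk SSSR, {\bf 165} (1965), 514--517.

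\bibitem{GLU} Greenleaf A., Lassas M., Uhlmann G., \emph{The Calder\'on problem for conormal potentials, I: Global uniqueness and reconstruction}, Comm. Pure Appl. Math., {\bf 56} (2003), 328--352.

\bibitem{Hab} Haberman B., \emph{Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys., {\bf 340} (2015), 639--659.

\bibitem{HT} Haberman B., Tataru D., \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J., {\bf 162} (2013), 497--516.

\bibitem{HKL} Ham S., Kwon Y., Lee S., \emph{Uniqueness in the Calder\'on problem and bilinear restriction estimates}, J. Funct. Anal., {\bf 281} (2021), 109119.

\bibitem{HM} Hryniv R.~O., Mykytyuk Ya.~V., \emph{Inverse spectral problems for Sturm--Liouville operators with singular potentials}, Inverse Problems, {\bf 19} (2003), 665--684.

\bibitem{MV} Maz'ya V.~G., Verbitsky I.~E., \emph{The Schr\"odinger operator on the energy space: boundedness and compactness criteria}, Acta Math., {\bf 188} (2002), 263--302.

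\bibitem{McL} McLean W., \emph{Strongly elliptic systems and boundary integral equations}, Cambridge University Press, Cambridge, 2000.

\bibitem{NSU} Nachman A., Sylvester J., Uhlmann G., \emph{An $n$-dimensional Borg--Levinson theorem}, Comm. Math. Phys., {\bf 115} (1988), 595--605.

\bibitem{NZSh} Neiman-Zade M.~I., Shkalikov A.~A., \emph{Schr\"odinger operators with singular potentials from spaces of multipliers}, Mat. Zametki, {\bf 66} (1999), 723--733.

\bibitem{Nov} Novikov R.~G., \emph{A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl., {\bf 22} (1988), 263--272.

\bibitem{PPU} P\"aiv\"arinta L., Panchenko A., Uhlmann G., \emph{Complex geometrical optics solutions for Lipschitz conductivities}, Rev. Mat. Iberoam., {\bf 19} (2003), 57--72.

\bibitem{Poh} Pohjola V., \emph{Multidimensional Borg--Levinson theorems for unbounded potentials}, Asymptot. Anal., {\bf 110} (2018), 203--226.

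\bibitem{PV} Ponce-Vanegas F., \emph{A bilinear strategy for Calder\'on's problem}, Rev. Mat. Iberoam., {\bf 37} (2021), 2119--2160.

\bibitem{SavSh} Savchuk A.~M., Shkalikov A.~A., \emph{Inverse problem for Sturm--Liouville operators with distribution potentials: reconstruction from two spectra}, Russ. J. Math. Phys., {\bf 12} (2005), 507--514.

\bibitem{SU} Sylvester J., Uhlmann G., \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math., {\bf 125} (1987), 153--169.

\end{thebibliography}
\end{document}
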